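# Admissible Representations of Diffeomorphism Groups.

Claude

*Autonomous unpublished manuscript*

AMS subject classification: 17B66, 22E65, 58A20.

**Abstract:** We classify the irreducible smooth Banach representations of the diffeomorphism group of a closed manifold of dimension at least two in which a compact subgroup has finite multiplicities. We assume neither a bound on the multiplicities nor an action of the algebra of functions. Every non-trivial such representation is a space of tensor fields, possibly with an infinite-dimensional fibre, or a space of exact forms.

## 0. Introduction.

Irreducible modules with finite-dimensional weight spaces for the Lie algebra of vector fields on a torus $\mathbb T^n$ were classified by Mathieu [M] for $n=1$ and by Billig and Futorny [BF] for all $n$. They are either subquotients of tensor modules or modules of highest weight type. The proof in [BF] rests on the description of jet modules, which carry a compatible action of functions [B], [R].

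The weight decomposition is the decomposition under the compact group of translations. On another manifold it is natural to take any compact group $K$ of transformations and ask that each irreducible representation of $K$ occur finitely many times. This is Harish-Chandra's condition of *admissibility*. For a non-commutative $K$ there is no lattice grading, and the arguments of [M] and [BF] break down. The work on spheres, on algebraic groups and on general affine varieties [BN], [BI], [BFN] takes an action of functions as part of the data. Large families of irreducible representations of diffeomorphism groups have been known since [I], [Ki], [VGG], but we know of no classification of the admissible ones for a non-commutative $K$, even on $S^2$.

In this paper we obtain such a classification for every closed manifold of dimension $n\ge2$ and every compact connected $K$. For spheres the result is especially easy to state.

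**Theorem.** *Let $n\ge2$. Up to infinitesimal equivalence, the irreducible smooth Banach representations of ${\rm Diff}_0(S^n)$ with finite $SO(n+1)$-multiplicities are in bijection with the simple $(gl_n,SO(n))$-modules $V$. The representation attached to $V$ is the space of tensor fields with fibre $V$, unless $V$ is an exterior power $\Lambda^k$ of the cotangent space. In that case it is the space of constants $(k=0)$ or of exact $k$-forms $(1\le k\le n)$.*

Thus the problem for ${\rm Diff}_0(S^n)$ is reduced to the Langlands classification for $GL_n^+(\mathbb R)$. When the manifold is a compact Lie group acting on itself, the fibres are finite-dimensional, and the action of functions postulated in [B] exists automatically, except on exact forms and the trivial representation. We also obtain a higher-dimensional counterpart of the theorem of Chari and Pressley [CP] on unitary Virasoro modules.

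The main new step is a locality theorem: in an admissible representation, the product of two vector fields with disjoint supports is zero. To prove it, we conjugate $K$ by a flow that contracts two small balls to their centres. In the limit $K$ degenerates to a group of commuting translations of the balls. The finite rank projections attached to $K$ converge to an integral over the states of total momentum zero. If both balls can carry momentum at once, this integral has infinite rank.

Several ingredients have earlier sources. The degeneration imitates the asymptotic theory of semisimple groups, and our condition on momenta is analogous to Kobayashi's criterion for admissible restrictions [Ko]. Compactly supported actions of the $ax+b$ group come from a known flattening trick (cf. [T]). The quadratic elements of Section 1 are the differentiators of [BF], and we use them to recover the action of functions as in [LLZ].

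Our results concern modules that integrate to the group, and density of smooth vectors is an assumption. We do not solve the purely algebraic problem for a non-commutative $K$. Already for tori it has further solutions, the highest weight modules of [BB].

The paper is organized as follows. Section 1 treats tensor modules. In Section 2 we define admissible representations and state the main theorems. Section 3 derives the classification from locality, which is proved in Section 4. Section 5 deals with spheres and with unitary representations.

## 1. Tensor modules.

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, $A$ is its algebra of smooth functions, and $\mathfrak g$ is its Lie algebra of smooth vector fields. We complexify $A$ and $\mathfrak g$ without comment. For a real field $X$, we write $\exp X$ for the time one map of the flow of $-X$. Then $\exp(tX)$ acts on functions with derivative $X$.

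Fix $o\in M$, and let $\mathfrak g_a$ be the space of fields vanishing at $o$ to order at least $a$. Thus $\mathfrak g_0=\mathfrak g$ and $[\mathfrak g_a,\mathfrak g_b]\subset\mathfrak g_{a+b-1}$. The algebras $\mathfrak g_1/\mathfrak g_{r+2}$ are finite-dimensional quotients of the algebra $W_n^+$ of [B]. In particular $\mathfrak g_1/\mathfrak g_2=gl_n$, where $E^p_j$ is the class of $z^p\partial_j$. We put $\Lambda^k=\Lambda^kT_o^*M$.

In this section a compact connected Lie group $K$, with Lie algebra $\mathfrak k\subset\mathfrak g$, acts transitively on $M$, and $H$ is the stabilizer of $o$. Let $A_K$ and $\mathfrak g_K$ be the spaces of $K$-finite functions and fields. They are dense in $A$ and $\mathfrak g$, so they realize all finite jets at $o$.

For a locally finite $H$-module $V$, let $T(V)$ be the space of $K$-finite functions $F:K\to V$ with $F(kh)=h^{-1}F(k)$. We use the standard equivalence between $H$-modules and $K$-equivariant $A_K$-modules in the following form:

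$$\text{every $K$-stable $A_K$-submodule }N\subset T(V)\text{ equals }T(V'),\quad V'=\{F(1)\mid F\in N\}.\tag{1.1}$$

A *$(gl_n,H)$-module* is a locally finite $H$-module with an $H$-equivariant action $\rho$ of $gl_n$, such that the two resulting actions of ${\rm Lie}\,H\subset\mathfrak g_1$ agree. For such $V$, the Lie derivative makes $T(V)$ a $\mathfrak g_K$-module, the *tensor module* with fibre $V$:

$$(XF)(k)=\frac{d}{dt}F(k\exp(-t\xi))\Big|_{t=0}+\rho(\eta)F(k),\qquad k^*X=\xi+\eta,\quad \xi\in\mathfrak k,\ \eta\in\mathfrak g_1.\tag{1.2}$$

If $\sigma$ is an irreducible representation of the finite group $\pi_0(H)$, we call $\Lambda^k\otimes\sigma$ *exceptional*. The module $T(\Lambda^k\otimes\sigma)$ consists of the $K$-finite $k$-forms with values in the flat bundle defined by $\sigma$. The differential $d$ commutes with $\mathfrak g_K$.

Put $\delta f=f\otimes1-1\otimes f$. Let $I^m\subset\mathfrak g\otimes\mathfrak g$ be the span of the elements $\delta f_1\cdots\delta f_m(X\otimes Y)$. It is invariant under diffeomorphisms and under ${\rm ad}\,\mathfrak g$. We let $X\otimes Y$ act on a module as the product $XY$, and write $fu=(f\otimes1)u$. For $\mathfrak g_K$-modules, all functions and fields are understood to be $K$-finite.

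**Lemma 1.** *Let $E$ be a module for $\mathfrak g$ or $\mathfrak g_K$, and let $(V,\rho)$ be a module for $\mathfrak g_1/\mathfrak g_{r+2}$, $r\ge0$. Let $v\mapsto\bar v$ be a linear map $E\to V$ intertwining the fields that vanish at $o$.*

*(a) For $u\in I^{2r+2}$, the vector $\overline{uv}$ depends only on $\bar v$, and $\overline{(fu)v}=\overline{((1\otimes f)u)v}=f(o)\overline{uv}$.*

*(b) Let $f(o)=0$ and $u=(\delta f)^{2r+2}(X\otimes Y)$. Then*

$$\overline{uv}=\begin{cases}(-1)^{r+1}\binom{2r+2}{r+1}\rho(f^{r+1}X)\rho(f^{r+1}Y)\bar v,&r\ge1,\\[2pt] -2\big(\rho(fX)\rho(fY)-(Xf)(o)\rho(fY)\big)\bar v,&r=0.\end{cases}$$

*Proof.* Since $\delta f=\delta(f-f(o))$, we have $I^m\subset\sum_{a+b=m}\mathfrak g_a\otimes\mathfrak g_b$. Let $X\in\mathfrak g_a$ and $Y\in\mathfrak g_b$, with $a+b\ge2r+2$. Then $\overline{XYv}$ equals

- $0$, if $a\ge r+2$;
- $\rho([X,Y])\bar v$, if $b\ge r+2$;
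- $\rho(X)\rho(Y)\bar v$, if $a=b=r+1$.

The second expression vanishes when $a+b\ge r+3$. In particular $\overline{XYv}=0$ when $a+b\ge2r+3$. This gives (a), and the binomial expansion gives (b). ∎

**Lemma 2.** *(a) A $gl_n$-module in which*

$$\rho(E^p_j)^2=\delta^p_j\,\rho(E^p_j)\quad\text{for all }p,j\tag{1.3}$$

*is a direct sum of modules $\Lambda^k$. A simple $(gl_n,H)$-module satisfying (1.3) is exceptional.*

*(b) $I^2$ acts by zero on forms with values in a flat bundle.*

*Proof.* (a) By the PBW theorem, $U(gl_n)$ acts through a finite-dimensional quotient. The operators $\rho(E_j^j)$ are commuting idempotents. So the module is semisimple, and its highest weights have the form $(1,\dots,1,0,\dots,0)$. Finally, ${\rm Lie}\,H$ acts trivially on ${\rm Hom}_{gl_n}(\Lambda^k,V)$.

(b) On forms, $\rho(fX)=df\wedge i_X$, so the second expression in Lemma 1(b) vanishes. By polarization the elements $(\delta f)^2(X\otimes Y)$ span $I^2$, and the point $o$ is arbitrary. ∎

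**Proposition 1.** *(a) Let $V$ be a simple non-exceptional $(gl_n,H)$-module. Then $T(V)$ is simple and $I^2T(V)=T(V)$. Non-isomorphic such $V$ give non-isomorphic modules.*

*(b) For $1\le k\le n$, every non-zero submodule of closed forms in $T(\Lambda^k\otimes\sigma)$ contains $dT(\Lambda^{k-1}\otimes\sigma)$. In particular the latter is simple.*

*Proof.* A $\mathfrak g_K$-submodule $N$ is $K$-stable, and its values at $1$ form a $(gl_n,H)$-submodule of the fibre. So in both cases a non-zero $N$ has the whole fibre as its space of values.

(a) Apply Lemma 1 to the map $F\mapsto F(1)$ and translate by $K$. We get $(fu)F=f\cdot uF$ for $u\in I^2$. Hence $I^2N$ is a $\mathfrak g_K$-submodule stable under $A_K$. It is non-zero, because (1.3) fails in $V$. By (1.1), $I^2N=T(V)$. An isomorphism $T(V)\to T(V')$ commutes with $u$ and with $fu$. It is therefore $A_K$-linear, and it induces an isomorphism of fibres.

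(b) The forms $i_X\omega$, with $X\in\mathfrak g_K$ and $\omega\in N$, span a $K$-stable $A_K$-module. By (1.1) it is $T(\Lambda^{k-1}\otimes\sigma)$. It remains to note that $d\,i_X\omega=X\omega\in N$. ∎

## 2. Admissible representations.

Let $G$ be the Fréchet Lie group ${\rm Diff}_0(M)$, the identity component of the diffeomorphism group, or any connected covering of it. Let $K\subset G$ be a compact connected Lie subgroup. We no longer assume that $K$ is transitive.

A *representation* is a strongly continuous action $\pi$ of $G$ on a complex Banach space $B$. It is *irreducible* if it has no proper non-zero closed invariant subspaces. By the uniform boundedness principle, $\|\pi(g)\|$ is bounded on compact subsets of $G$. Let $E\subset B$ and $E'\subset B^*$ be the spaces of vectors whose orbit maps are smooth in the norm topology.

**Definition.** A representation is *smooth* if $E$ is dense in $B$ and $E'$ separates the points of $B$. It is *admissible* if every irreducible representation of $K$ has finite multiplicity in $B$.

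For a unitary representation, smoothness just means that $E$ is dense. The standard facts on smooth vectors can be found in [N]. The Lie algebra acts on $E$, and $\pi(g)\pi(X)\pi(g)^{-1}=\pi(g_*X)$. Write $\|\cdot\|_s$ for the $C^s$-norm on $\mathfrak g$. Differentials of orbit maps are continuous. Hence, given $v\in E$, $w\in E'$ and $m$, there are $C$ and $s$ such that

$$\|\pi(X_1\cdots X_m)v\|\le C\prod_i\|X_i\|_s,\qquad|\langle w,\pi(X_1\cdots X_m)v'\rangle|\le C\|v'\|\prod_i\|X_i\|_s\tag{2.1}$$

for all $X_i\in\mathfrak g$ and $v'\in E$.

We give $E$ the topology defined by the seminorms $\sup\|\pi(X_1\cdots X_j)v\|$, where $0\le j\le m$ and the $X_i$ range over a compact subset of $\mathfrak g$. Both $G$ and $\mathfrak g$ act on $E$ by continuous operators, orbit maps are smooth, and integrals over compact subgroups converge in $E$.

Suppose that $\pi$ is smooth and admissible. For a $K$-finite function $c$ on $K$, the operator $\pi(c)=\int_Kc(k)\pi(k)\,dk$ has finite rank. Applying the isotypic projections to $E$ and $E'$, we see that $E$ contains the space $B_K$ of $K$-finite vectors, and that $E'$ contains all $K$-finite functionals. The space $B_K$ is dense in $E$ and is a $\mathfrak g_K$-module. Two representations are *infinitesimally equivalent* if these modules are isomorphic.

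If $\pi$ is irreducible, a non-zero closed invariant subspace of $E$ is dense in $B$, so it contains $B_K$. Thus $E$ is topologically irreducible as well.

We can now state the main results.

**Theorem 1.** *Let $\pi$ be a smooth admissible representation.*

*(a) If $K$ is not transitive on $M$, then $G$ acts trivially.*

*(b) If $X,Y\in\mathfrak g$ have disjoint supports, then $\pi(X)\pi(Y)=0$ on $E$.*

**Theorem 2.** *Let $\pi$ be a non-trivial irreducible smooth admissible representation. Then $M=K/H$, and the $\mathfrak g_K$-module $B_K$ is isomorphic to one of the following:*

*(i) $T(V)$, where $V$ is a simple non-exceptional $(gl_n,H)$-module with finite $H$-multiplicities;*

*(ii) $dT(\Lambda^{k-1}\otimes\sigma)$, where $1\le k\le n$ and $\sigma$ is an irreducible representation of $\pi_0(H)$.*

*The two cases exclude each other, and in case (i) the module $V$ is determined by $\pi$.*

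In particular, if $H$ is finite, for instance if $M=K$, then $V$ is finite-dimensional.

## 3. Structure of irreducible representations.

In this section we deduce Theorem 2 from Theorem 1, whose proof is postponed to Section 4. Let $\pi$ be as in Theorem 2. By Theorem 1(a), $K$ is transitive.

Let $P$ be the stabilizer of $o$ in $G$, and let $P_0$ be its identity component. Then $G=KP$. We also have $P=HP_0$. Indeed, join $1$ to $p\in P$ by a path $g(t)$, lift $g(t)o$ to a path $k(t)$ in $K$, and consider the path $k(t)^{-1}g(t)$ in $P$.

**Lemma 3.** *We have $\pi(I^m)=0$ for some $m$.*

*Proof.* Take $0\ne v\in E$. By (2.1), the Schwartz kernels of the bilinear forms $\langle w,\pi(X)\pi(Y)v\rangle$, $w\in B^*$, are distributions on $M\times M$ of order bounded independently of $w$. By Theorem 1(b), they are supported on the diagonal. So they annihilate all sections vanishing on the diagonal to a fixed high order [H, Theorem 2.3.3]. Hence $\pi(I^m)v=0$ for some $m$. The vectors killed by $I^m$ form a closed invariant subspace of $E$, which must be all of $E$. ∎

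**Lemma 4.** *There is a non-zero continuous functional on $E$ that vanishes on $\pi(\mathfrak g_m)E$.*

*Proof.* For a $K$-finite $w\in E'$ and $v\in E$, consider the distribution $\Theta_{w,v}(X)=\langle w,\pi(X)v\rangle$. Its Lie derivative along $\xi\in\mathfrak k$ is $\Theta_{\xi w,v}+\Theta_{w,\xi v}$. The space $U(\mathfrak k)w$ is finite-dimensional. So by (2.1), all iterated $\mathfrak k$-derivatives of $\Theta_{w,v}$ have one and the same bounded order.

Since $\mathfrak k$ spans every tangent space, elliptic regularity shows that $\Theta_{w,v}$ is a smooth section, depending continuously on $v\in E$. As $\pi$ is non-trivial, some such section is non-zero. After a translation by $K$, it is non-zero at $o$. Let $\ell(v)$ be a non-zero component of $\Theta_{w,v}(o)$.

Let $Y=f_1\cdots f_mY_0$ with $f_i(o)=0$. Such fields span $\mathfrak g_m$. Expanding the relation $\pi(\delta f_1\cdots\delta f_m(X\otimes Y_0))v=0$ expresses $\Theta_{w,\pi(Y)v}$ as a sum of smooth sections, each multiplied by some $f_i$. Hence $\ell(\pi(Y)v)=0$. ∎

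Choose the smallest $r\ge0$ for which some non-zero continuous functional $\ell$ vanishes on $\pi(\mathfrak g_{r+2})E$. Put

$$V=E/\{v\mid\ell(\pi(p)v)=0\text{ for all }p\in P\}.$$

This is a Hausdorff locally convex space with actions $\rho$ of $P$ and of $\mathfrak g_1/\mathfrak g_{r+2}$. Denote the quotient map by $v\mapsto\bar v$, and define

$$\Psi v:G\to V,\qquad\Psi v(g)=\overline{\pi(g^{-1})v}.$$

The kernel of $\Psi$ is a proper closed invariant subspace, so $\Psi$ is injective. Since $G=KP$, the function $\Psi v$ is determined by its restriction to $K$.

Let $V_0$ be the image of $B_K$ in $V$. It is dense, locally finite under $H$, and stable under $\mathfrak g_1$. We have $\Psi(B_K)\subset T(V_0)$.

**Lemma 5.** *Suppose that $\pi(I^{2r+2})\ne0$. Then $\Psi(B_K)=T(V_0)$, and $V_0$ has finite $H$-multiplicities. Every closed $P$-stable subspace $V'\subset V$ with $V'\cap V_0\ne0$ equals $V$.*

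*Proof.* Let $E_1$ be the span of $\pi(I^{2r+2})E$. By Lemma 1(a),

$$\Psi(\pi(fu)v)(g)=f(go)\,\Psi(\pi(u)v)(g),\qquad u\in I^{2r+2}.$$

So $\Psi(E_1)$ is stable under $A$. The space $E_1$ is $G$-invariant and hence dense in $B$. Therefore $B_K$ is spanned by the vectors $\pi(c)v$ with $v\in E_1$ and $c$ a $K$-finite function.

For $f\in A_K$, write $f(kx)=\sum_jc_j(k)f_j(x)$, and choose $v_j\in E_1$ with $\Psi v_j=f_j\Psi v$. Then

$$f\cdot\Psi(\pi(c)v)=\sum_j\Psi(\pi(cc_j)v_j)\in\Psi(B_K).$$

By (1.1), $\Psi(B_K)=T(V_0)$. Every irreducible representation of $H$ occurs in some irreducible representation of $K$. So Frobenius reciprocity shows that $V_0$ has finite multiplicities.

Finally, $\{v\mid\Psi v(G)\subset V'\}$ is a closed invariant subspace of $E$. It contains $\Psi^{-1}T(V'\cap V_0)\ne0$, so it equals $E$. ∎

The next lemma shows that higher jets do not occur.

**Lemma 6.** *We have $r=0$.*

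*Proof.* Suppose that $r\ge1$. The finite-dimensional space $L=\mathfrak g_{r+1}/\mathfrak g_{r+2}$ acts on $V$ by commuting operators. It suffices to prove that $\rho(L)^d=0$ for some $d$. Indeed, the span of $\rho(L)V$ is then not dense in $V$, and the Hahn–Banach theorem contradicts the minimality of $r$.

If $\pi(I^{2r+2})=0$, then $\rho(f^{r+1}X)^2=0$ whenever $f(o)=0$, by Lemma 1(b). These elements span $L$, so we are done.

Otherwise Lemma 5 applies. Let $D$ be an $H$-invariant field that agrees near $o$ with the Euler field in $H$-linear coordinates. Let $q=\sum Z_j^2$, where $\{Z_j\}$ is an orthonormal basis for an $H$-invariant inner product on the real space $L$. The operators $\rho(D)$ and $\rho(q)$ preserve the finite-dimensional isotypic components of $V_0$, and

$$[\rho(D),\rho(q)]=2r\rho(q).$$

So $\rho(q)$ is nilpotent on these components. Choose $0\ne\bar v\in V_0$ with $\rho(q)\bar v=0$.

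For $p\in P$ and real $Z\in\mathfrak g_{r+1}$, put $\varphi_p(Z)=\ell(\pi(p\exp Z)v)$. Since $[\mathfrak g_{r+1},\mathfrak g_{r+1}]\subset\mathfrak g_{r+2}$, differentiating $\varphi_p$ in the direction $Z'$ replaces $v$ by $\pi(Z')v$. Thus $\varphi_p$ descends to a harmonic function on $L$.

We claim that it has polynomial growth of an order independent of $p$. With $g=\exp(tD)\exp(Z)\exp(-tD)$, we have $\varphi_p(e^{rt}Z)=\ell(\pi(pg)v)$. The functional $\ell\circ\pi(p)$ is bounded by a seminorm involving at most $m'$ vector fields, with $m'$ independent of $p$. Moreover,

$$\|\pi(X_1\cdots X_j)\pi(g)v\|\le\|\pi(g)\|\,\|\pi(g^*X_1\cdots g^*X_j)v\|.$$

For $Z$ in a compact set, both $\|\pi(g)\|$ and the norm of $g^*$ on $C^s$ fields grow at most exponentially in $t$. So the claim follows from (2.1).

By Liouville's theorem, the $\varphi_p$ are polynomials of bounded degree. Therefore $\rho(L)^d\bar v=0$ for some $d$, and $V_0$ contains a non-zero vector killed by $L$. The vectors of $V$ killed by $L$ form a closed $P$-stable subspace. By Lemma 5, $\rho(L)=0$. ∎

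*Proof of Theorem 2.* By Lemma 6, $V_0$ is a $(gl_n,H)$-module. Comparison with (1.2) shows that $\Psi:B_K\to T(V_0)$ is a homomorphism of $\mathfrak g_K$-modules.

Suppose first that (1.3) fails in $V$, and hence in $V_0$. Then $\pi(I^2)\ne0$ by Lemma 1(b). Lemma 5 gives $B_K\cong T(V_0)$, with $V_0$ of finite multiplicities. We must show that $V_0$ is simple.

Let $V_1\subset V_0$ be a non-zero submodule. Take $\bar v\in V_1$ and a continuous functional $\ell'$ on $V$ vanishing on $V_1$. The function $p\mapsto\ell'(\rho(p)\bar v)$ has zero derivative along $\mathfrak g_2$, so it is locally the pull-back of a function on $GL_n(\mathbb R)$. In $H$-orthonormal coordinates, the element $\sum(E_j^p)^2$ commutes with $H$. Hence a non-zero polynomial in it kills $\bar v$. Our function thus satisfies an elliptic equation with analytic coefficients, and so is analytic.

Its Taylor series at $1$ is zero, so it vanishes on $P_0$. Since $P=HP_0$, the closure of $V_1$ is $P$-stable. By Lemma 5, $V_1$ is dense in $V$. Applying the $H$-isotypic projections gives $V_1=V_0$. This is case (i).

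Now suppose that (1.3) holds in $V$. Lemma 2(a), applied to the continuous dual, gives a non-zero continuous $gl_n$-homomorphism $V\to\Lambda^k$ for some $k$. The group $P$ acts on the space of such homomorphisms through $P/P_0$, which is a quotient of $\pi_0(H)$. We obtain a non-zero continuous $P$-map $V\to\Lambda^k\otimes\sigma$, with $\sigma$ irreducible.

Composing it with $\Psi$ gives a continuous equivariant embedding of $E$ into the smooth $k$-forms with values in the flat bundle $\sigma$. The composition of this embedding with $d$ is either zero or injective. In the second case we use that composition instead, and replace $k$ by $k+1$. So we may assume that $E$ consists of closed $k$-forms. Here $k\ge1$, since $\pi$ is non-trivial.

By Cartan's formula, the span of $\pi(\mathfrak g)E$ consists of exact forms. This span is dense in $B$, so its isotypic projections exhaust $B_K$. Thus $B_K\subset dT(\Lambda^{k-1}\otimes\sigma)$, and Proposition 1(b) gives equality. This is case (ii).

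The last assertions of the theorem follow from Lemma 2(b) and Proposition 1(a). ∎

## 4. Locality.

We now prove Theorem 1. The representation $\pi$ is smooth and admissible, but not necessarily irreducible.

Let $S=\{x_i\}\subset M$ consist of one or two points. Choose a $K$-invariant Riemannian metric. Rescale it so that the balls $O_i$ of radius $4$ around the $x_i$ are embedded and disjoint, and let $z$ denote normal coordinates in each of them.

Fix a smooth function $\phi\ge0$ that equals $1$ on $[0,2]$, is positive on $[0,3)$, and vanishes on $[3,\infty)$. Put

$$D_i=\phi(|z|)\sum_jz^j\partial_j\ \text{ on }O_i,\qquad D=\sum_iD_i,\qquad a_t=\exp(tD).$$

Then $a_t(z)=e^{-t}z$ for $|z|\le2$ and $t\ge0$. Fix $\gamma\ge0$ with $\|\pi(a_t)\|\le Ce^{\gamma|t|}$.

**Lemma 7.** *If $Y\in\mathfrak g$ vanishes on $S$, then for all $s$ and all $\epsilon>0$,*

$$\|a_t^*Y\|_s\le C_{s,\epsilon}\,e^{\epsilon t}\|Y\|_{s+1},\qquad t\ge0.$$

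*Proof.* Outside the balls of radius $3$, $a_t$ is the identity. For $|z|\le2$ we have $(a_t^*Y)(z)=e^tY(e^{-t}z)$, which is bounded in $C^s$ because $Y(0)=0$.

On $0<|z|<4$, use the coordinates $z=e^\varrho\theta$ with $\theta\in S^{n-1}$. Since $Y(0)=0$, the coefficients of $Y$ in these coordinates, and their derivatives up to order $s$, are bounded by $C\|Y\|_{s+1}$. We have $a_t(\varrho,\theta)=(\beta_t(\varrho),\theta)$, where $\beta_t$ is the flow of $-\psi\,\partial_\varrho$ and $\psi(\varrho)=\phi(e^\varrho)$. Consequently

$$\log\beta_t'(\varrho)=-\int_0^t\psi'(\beta_\tau(\varrho))\,d\tau .$$

The set where $|\psi'|\ge\epsilon$ is compact, and $\psi>0$ on it. So every trajectory spends a uniformly bounded time there, and $|\log\beta_t'|\le\epsilon t+C_\epsilon$.

Differentiating the formula and using induction, we see that $1/\beta_t'$ and every derivative of $\beta_t$ are $O(e^{\epsilon t})$ for every $\epsilon>0$. This gives the estimate on $2\le|z|\le3$. ∎

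Put $Q=\bigoplus_iT_{x_i}M$.

**Lemma 8.** *For $Y\in\mathfrak g$, the limit $X_y=\lim_{t\to+\infty}e^{-t}a_t^*Y$ exists in $\mathfrak g$ and depends only on $y=Y|_S\in Q$. The fields $X_y$ commute and satisfy $a_t^*X_y=e^tX_y$. They are supported in the closed balls of radius $3$, and $X_y$ is the constant field $y_i$ on the ball $|z|\le2$ around $x_i$.*

*Proof.* If $y=0$, the limit is zero by Lemma 7. So we may take $Y$ constant for $|z|\le2$ and supported in $|z|\le3$. Then

$$\frac d{dt}\big(e^{-t}a_t^*Y\big)=-e^{-t}a_t^*\big([D,Y]+Y\big).$$

The field $[D,Y]+Y$ vanishes on $S$, so this derivative is integrable by Lemma 7.

The remaining properties are now clear, except for commutativity. The field $Z=[X_y,X_{y'}]$ vanishes on $S$ and satisfies $a_t^*Z=e^{2t}Z$. By Lemma 7, $Z=0$. ∎

Thus $R(y)=\pi(\exp X_y)$ is a representation of the additive group $Q$. Since $a_{-t}\exp(X_y)a_t=\exp(X_{e^ty})$, we have

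$$\|R(y)\|\le C(1+|y|)^{2\gamma}.\tag{4.1}$$

Let $\Gamma=\prod_i(\mathbb R_{>0}\times SO(n))$ act on $Q$ by dilations and rotations of the summands. Every element of $\Gamma$ acts on the fields $X_y$ as conjugation by an element of $G$. For dilations we use $\exp(tD_i)$. For rotations we use the exponential of a rotation field cut off in $3\le|z|<4$.

The stabilizer $H_S$ of the set $S$ in $K$ acts by isometries. It therefore commutes with $a_t$, and $h_*X_y=X_{hy}$ for $h\in H_S$.

Let $\Delta_i=\sum_eX_e^2\in U(\mathfrak g)$, where $e$ runs over an orthonormal basis of $T_{x_i}M$, and let $\Delta=\prod_i\Delta_i$. The element $\Delta$ is invariant under $H_S$, and $\Gamma$ multiplies it by scalars. Fix $N$ with $2N\ge2\gamma+\dim Q+2$.

**Lemma 9.** *Let $\mathcal C\subset G$ be a compact set, no element of which preserves $S$. For $w\in E'$ and $v\in E$,*

$$|\langle w,\pi(a_{-t}ga_t)\pi(\Delta^N)v\rangle|\le Ce^{-(\dim Q+1)t},\qquad g\in\mathcal C,\quad t\ge0.$$

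*Proof.* For each $g\in\mathcal C$ there is an $i$ with $gx_i\notin S$. Cover $\mathcal C$ by finitely many compact pieces. We may then assume that there is one ball $O\subset O_i$ around $x_i$ with $gO\cap S=\emptyset$ for all $g\in\mathcal C$.

Let $\mathfrak g(O)$ be the subalgebra of fields with compact support in $O$, and let $\mathfrak g_S$ be the subalgebra of fields vanishing on $S$. Their sum is the subalgebra of fields vanishing on $S\setminus\{x_i\}$. It contains $X_e$ for $e\in T_{x_i}M$. By the PBW theorem,

$$\Delta_i^N=\sum_ju_ju_j',\qquad u_j\in U(\mathfrak g(O)),\quad u_j'\in U(\mathfrak g_S).$$

Write $\pi(\Delta^N)v=\pi(\Delta_i^N)v'$. Since $(a_t)_*\Delta_i=e^{-2t}\Delta_i$, we have

$$\pi(a_{-t}ga_t)\pi(\Delta_i^N)v'=e^{-2Nt}\sum_j\pi(a_t^*g_*u_j)\,\pi(a_{-t}ga_t)\,\pi(a_t^*u_j')v'.$$

All factors of $g_*u_j$ and of $u_j'$ vanish on $S$. By Lemma 7 with a small $\epsilon$, and by (2.1), the two outer operators contribute $O(e^t)$ to the pairing with $w$. The middle operator has norm $O(e^{2\gamma t})$. The choice of $N$ gives the result. ∎

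For $|y|=1$, the diffeomorphism $\exp X_y$ sends $x_i$ to the point $-y_i$ of $O_i$, so it does not preserve $S$. Hence Lemma 9 gives

$$f_{w,v,h}(y):=\langle w,\pi(h)R(y)\pi(\Delta^N)v\rangle=O\big((1+|y|)^{-\dim Q-1}\big),\tag{4.2}$$

uniformly in $h\in H_S$.

Let $Q_0=\{\xi|_S\mid\xi\in\mathfrak k\}\subset Q$. The next lemma is the degeneration of $K$ described in the Introduction.

**Lemma 10.** *Let $c$ be a $K$-finite function on $K$. The bilinear form*

$$\Phi(w,v)=\int_{H_S}c(h)\int_{Q_0}f_{w,v,h}(y)\,dy\,dh$$

*on $E'\times E$ has rank at most ${\rm rk}\,\pi(c)$.*

*Proof.* A pointwise limit of bilinear forms of rank at most $d$ has rank at most $d$. So it suffices to show that a positive multiple of $\Phi$ is the limit, as $t\to+\infty$, of

$$e^{t\dim Q_0}\int_Kc(k)\,\langle w,\pi(a_{-t}ka_t)\pi(\Delta^N)v\rangle\,dk.\tag{4.3}$$

Choose a complement $\mathfrak q$ to ${\rm Lie}\,H_S$ in $\mathfrak k$. Restriction to $S$ identifies it with $Q_0$, and gives it a norm. For large $s_0$, the map $(h,\xi)\mapsto h\exp\xi$, with $\xi\in\mathfrak q$ and $|\xi|\le e^{-s_0}$, parametrizes a closed tubular neighbourhood of $H_S$. By Lemma 9, the complement of this tube contributes $O(e^{-t})$ to (4.3).

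In the tube, substitute $\xi=e^{-t}\zeta$. The Jacobian cancels the factor $e^{t\dim Q_0}$. By Lemma 8,

$$a_{-t}\,h\exp(e^{-t}\zeta)\,a_t=h\exp(e^{-t}a_t^*\zeta)\longrightarrow h\exp X_{\zeta|_S}.$$

This gives pointwise convergence of the integrand, and a uniform bound for $|\zeta|\le1$.

For $|\zeta|=e^\tau\ge1$, put $s=t-\tau\ge s_0$ and $\hat\zeta=\zeta/|\zeta|$. Then

$$h\exp(e^{-t}a_t^*\zeta)=a_{-\tau}\,g\,a_\tau,\qquad g=h\exp(e^{-s}a_s^*\hat\zeta).$$

These elements $g$, together with their limits at $s=\infty$, form a compact set. None of them preserves $S$. For finite $s$, this is because $\exp(e^{-s}\hat\zeta)\notin H_S$. For $s=\infty$, it was noted before (4.2).

By Lemma 9, the integrand is $O(|\zeta|^{-\dim Q-1})$, uniformly in $t$. Dominated convergence completes the proof. ∎

**Proposition 2.** *Suppose that some covector $p=(p_i)\in Q^*$, with all $p_i\ne0$, vanishes on $Q_0$. Then $\pi(\Delta^N)=0$.*

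*Proof.* Fix $c$, and let $E_0=\{v\mid\Phi(\cdot,v)=0\}$. By Lemma 10, $E_0$ has finite codimension $d$.

The space $E_0$ is stable under $\Delta$, which can be moved across to $w$. It is also stable under $a_t$, which can be moved across to $w$ at the cost of a scalar. On $E/E_0$, the operator $\Delta$ is conjugate to $e^{2|S|t}\Delta$ for all $t$, so it is nilpotent. Therefore

$$\Phi\big(w,\pi(\Delta^d)R(y)v\big)=0\qquad\text{for all }y\in Q.$$

Put $f=\int_{H_S}c(h)f_{w,v,h}\,dh$, and regard $\Delta$ as a differential operator with constant coefficients on $Q$. By (4.2), both $f$ and $\Delta^df$ are integrable. We have just shown that the integral of $\Delta^df$ over every coset of $Q_0$ is zero. Hence the Fourier transform of $\Delta^df$ vanishes at $p$:

$$\prod_i|p_i|^{2d}\,\hat f(p)=0.$$

So $\hat f(p)=0$. The restrictions of the functions $c$ are dense in $C(H_S)$, and $\hat f_{w,v,h}(p)$ is continuous in $h$. It follows that $\hat f_{w,v,1}(p)=0$ for all $w$ and $v$.

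The set of covectors at which all the functions $\hat f_{w,v,1}$ vanish is closed and $\Gamma$-invariant. Since $n\ge2$, the orbit $\Gamma p$ is dense in $Q^*$. Thus $f_{w,v,1}=0$ for all $w$ and $v$. Setting $y=0$ gives $\pi(\Delta^N)=0$. ∎

This is the only place in the proof of Theorem 1 where $n\ge2$ is used. On a circle, rotations cannot reverse the sign of a momentum.

**Lemma 11.** *Let $F\subset E$ be a subspace stable under $\mathfrak g(O_i)$, with $\pi(\Delta_i^N)F=0$. Then $\pi(\mathfrak g(O_i'))F=0$, where $O_i'$ is the unit ball around $x_i$.*

*Proof.* For $v\in F$ and $w\in E'$, the function $\langle w,R(y)v\rangle$ on $T_{x_i}M$ is polyharmonic. By (4.1), it is a polynomial of degree at most $2\gamma$. Let $X=X_e$ be the field equal to $\partial_1$ on $O_i'$. Then $\pi(X)^mF=0$ for $m>2\gamma$.

Consequently, the annihilator of $F$ in $\mathfrak g(O_i)$ contains $({\rm ad}\,X)^{2m}\mathfrak g(O_i)$. In particular it contains fields equal to $\partial_1$ and to $z^1\partial_1$ on $O_i'$. This annihilator is an ideal. For $Z\in\mathfrak g(O_i')$, it therefore contains

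$$[\partial_1,z^1Z]-[z^1\partial_1,Z]=Z+Z(z^1)\partial_1.$$

These elements exhaust $\mathfrak g(O_i')$. ∎

*Proof of Theorem 1.* (a) If $K$ is not transitive, no orbit is open. So for any one-point set $S$ we have $Q_0\ne Q$, and Proposition 2 applies. By Lemma 11, all fields supported near that point act by zero. A partition of unity gives $\pi(\mathfrak g)=0$. Since $G$ is connected and $E$ is dense, $G$ acts trivially.

(b) Let $S=\{x_1,x_2\}$, and join $x_1$ to $x_2$ by a geodesic with initial and final velocities $p_1$ and $-p_2$. The inner product of a Killing field with the velocity is constant along a geodesic. Hence $(p_1,p_2)$ is orthogonal to $Q_0$. By Proposition 2, $\pi(\Delta_1^N)\pi(\Delta_2^N)=0$.

Fields supported in $O_1$ commute with fields supported in $O_2$. Lemma 11, applied to $F=\pi(\Delta_2^N)E$, shows that $\pi(\Delta_2^N)$ kills $\pi(\mathfrak g(O_1'))E$. Applying the lemma again, to the span of the latter set, gives

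$$\pi(\mathfrak g(O_2'))\,\pi(\mathfrak g(O_1'))=0.$$

The distinct points $x_1,x_2$ were arbitrary, so partitions of unity complete the proof. ∎

## 5. Spheres and unitary representations.

*Proof of the Theorem from the Introduction.* Here $K=SO(n+1)$, and $H=SO(n)$ is connected. By Theorem 2, every representation in question is infinitesimally equivalent to one on the list.

Conversely, let $V$ be a simple $(gl_n,SO(n))$-module. By theorems of Harish-Chandra and Casselman [W, Chapters 3 and 4], $V$ has finite multiplicities, and it is the module of $SO(n)$-finite vectors in a continuous representation of $GL_n^+(\mathbb R)$ on a Hilbert space. Form the associated bundle over $S^n$ from the oriented frame bundle.

The group $G$ acts continuously on the $L^2$-sections of this bundle, and the $K$-finite sections form $T(V)$. These sections are smooth vectors, and the same holds for the dual bundle. So the representation is smooth, and it is admissible by Frobenius reciprocity. For non-exceptional $V$, it is irreducible by Proposition 1(a). In the same way, the $L^2$-closure of the exact $k$-forms is smooth, admissible and irreducible, by Proposition 1(b).

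It remains to distinguish the modules of exact forms of different degrees. Let $f_j$ be the coordinate functions on $S^n\subset\mathbb R^{n+1}$, and let $X_j$ be their gradients, so that $\sum df_j\otimes X_j={\rm Id}$. For a closed $k$-form $\omega$, Cartan's formula gives

$$\sum_j\big(\delta f_j(X_j\otimes Y)\big)\omega=-d\sum_ji_{X_j}(df_j\wedge i_Y\omega)=-(n-k+1)\,Y\omega.$$

So the module determines $k$. ∎

We return to an arbitrary $M$ and $K$.

**Theorem 3.** *Let $\pi$ be a non-trivial irreducible smooth admissible unitary representation. Then $B_K\cong T(V)$, with $V$ as in Theorem 2(i). Moreover, $V$ has a positive definite Hermitian form for which the operators $\rho(e)-\frac12{\rm tr}\,e$, $e\in gl_n(\mathbb R)$, are skew-Hermitian.*

In other words, $B_K$ consists of half-densities with values in a unitary module. These are representations of the kind constructed in [Ki].

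*Proof.* Suppose that case (ii) of Theorem 2 holds. Then $\pi(I^2)=0$. Take a real field $X$, a real function $\theta$, and $f=e^{i\lambda\theta}$ with $\lambda\in\mathbb R$. The relation $\pi(\delta f\,\delta\bar f\,(X\otimes X))=0$ gives

$$\|\pi(fX)v\|^2+\|\pi(\bar fX)v\|^2=2\|\pi(X)v\|^2.$$

Hence $\langle\pi([fX,\bar fX])v,v\rangle$ is bounded in $\lambda$. But $[fX,\bar fX]=-2i\lambda(X\theta)X$, so $\pi((X\theta)X)=0$. Such fields span $\mathfrak g$, which is a contradiction.

Thus $B_K\cong T(V)$. For $u\in I^2$, the adjoint of $\pi(u)$ is $\pi(u^*)$, where $u^*\in I^2$ is obtained by exchanging the tensor factors and conjugating. By Lemma 1(a), these operators commute with $A_K$, and

$$\langle f\,uF,F'\rangle=\langle F,\bar f\,u^*F'\rangle=\langle uF,\bar fF'\rangle.$$

Since $I^2T(V)=T(V)$, the adjoint of multiplication by $f$ is multiplication by $\bar f$.

The inner product is therefore a $K$-invariant functional on $T(V)\otimes_{A_K}\overline{T(V)}=T(V\otimes\overline V)$. By Frobenius reciprocity it equals $\int_M(F,F')$, for an $H$-invariant Hermitian form on $V$. Multiplying $F$ by functions concentrated near $o$ shows that this form is positive semidefinite. Its radical is zero, since it would give null vectors in $T(V)$.

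For a real $X\in\mathfrak g_K$, the function

$$(XF,F')+(F,XF')-{\rm div}\big((F,F')X\big)$$

is $A_K$-linear in $F$ and has integral zero. So it vanishes identically. Evaluating it at $o$, for $X$ vanishing at $o$, gives the last assertion. ∎
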